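\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathbf{dist}}
\newcommand{\midp}{\operatorname{mid}}
\newcommand{\Reroute}{\textnormal{\textsc{Reroute}}}
\newcommand{\Sample}{\textnormal{\textsc{Sample}}}

\title{Fully-Dynamic All-Pairs Shortest Paths:\\ Almost Quadratic Worst-Case Time and Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of maintaining the exact distance matrix of a real-weighted directed graph without negative cycles under vertex insertions and deletions. One update can change $\Omega(n^2)$ distances, and Demetrescu and Italiano [STOC '03] achieved $\Ot(n^2)$ \emph{amortized} update time. The best \emph{worst-case} bounds are $\Ot(n^{2+41/61})$ for deterministic algorithms [Chechik and Zhang, SODA '23] and $\Ot(n^{2.5})$ for Monte Carlo algorithms [Mao, STOC '24]. The exponent $2.5$ was conjectured to be optimal. We show that the optimal exponent is $2$:
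\begin{itemize}
\item For every constant $\epsilon>0$, we give a deterministic data structure with worst-case update time and space $O(n^{2+\epsilon})$.
\item We give a Las-Vegas data structure that uses $\Ot(n^2)$ space and processes each update in $\Ot(n^2)$ time with high probability, against an adaptive adversary.
\end{itemize}
Both data structures are combinatorial.
\end{abstract}

\section{Introduction}

The amortized complexity of maintaining all distances in a changing graph has been known up to logarithmic factors for more than twenty years. An amortized algorithm may, however, spend as long on a single update as a computation from scratch would take. All known ways of preventing this lose a factor of at least $\sqrt n$. In this article we remove that loss.

\paragraph{The problem.} In the fully-dynamic All-Pairs Shortest Paths (APSP) problem, a directed graph $G$ with real edge weights and at most $n$ vertices changes over time. An update inserts or deletes a vertex together with its incident edges. After each update we must produce the distance matrix, and we want to bound the time of every individual update. As in \cite{ACK17,Mao24}, we assume that $G$ never contains a negative cycle. Deleting the center of a star changes $\Omega(n^2)$ entries of the matrix, so $\Omega(n^2)$ time is necessary.

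\paragraph{Related Work.} Demetrescu and Italiano \cite{DI04} obtained $\Ot(n^2)$ amortized update time with roughly cubic space, and Thorup \cite{Tho04} simplified and extended their algorithm. The first subcubic worst-case bound, $\Ot(n^{2+3/4})$, is also due to Thorup \cite{Tho05}. Abraham, Chechik and Krinninger \cite{ACK17} reduced it to $\Ot(n^{2+2/3})$ with a Monte Carlo algorithm.

Our starting point is the work of Probst Gutenberg and Wulff-Nilsen \cite{PW20}. Their main theorem gives deterministic worst-case update time $\Ot(n^{2+5/7})$, and $\Ot(n^{2.6})$ for unweighted graphs. They also give a Las-Vegas data structure with update time $\Ot(n^{2+2/3})$ and space $\Ot(n^2)$. They leave open whether update time and space can both be $\Ot(n^2)$, even with amortization.

Chechik and Zhang \cite{CZ23} improved the deterministic bound for weighted graphs to $\Ot(n^{2+41/61})$. Mao \cite{Mao24} then gave a Monte Carlo data structure with update time $\Ot(n^{2.5})$ and space $\Ot(n^2)$. To our knowledge these are the best previous bounds. The value $n^{2.5}$ was identified as a barrier in \cite{ACK17}, and \cite{Mao24} states the conjecture that worst-case update time $O(n^{2.5-\epsilon})$ is impossible. Near-quadratic worst-case time was known when the order of the deletions is given in advance \cite{PR23,BFNP24}.

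\paragraph{Our results.} Our main theorem determines the exponent of the problem and disproves this conjecture.

\begin{theorem}\label{thm:det}
For every constant $\epsilon>0$, there is a deterministic data structure for fully-dynamic APSP with worst-case update time $O(n^{2+\epsilon})$ and space $O(n^{2+\epsilon})$.
\end{theorem}

With randomization the overhead becomes polylogarithmic. This answers the question on time and space from \cite{PW20} for Las-Vegas algorithms, and does so without amortization.

\begin{theorem}\label{thm:rand}
There is a Las-Vegas data structure for fully-dynamic APSP that uses $\Ot(n^2)$ space. Its output is always correct, and each update takes $\Ot(n^2)$ time with probability at least $1-n^{-c}$, for any chosen constant $c$. The updates may depend on the previous outputs.
\end{theorem}

The initial graph is preprocessed in time $O(n^{3+\epsilon})$ and $\Ot(n^3)$, respectively. Unlike the Las-Vegas bound in \cite{PW20}, the time bound of Theorem~\ref{thm:rand} assumes that the adversary does not see the random bits.

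\paragraph{Our Techniques.} We keep the general plan of \cite{ACK17,PW20,Mao24}. One stores paths of low congestion, so that a deletion destroys few of them. Paths that cannot be treated in this way are passed to a layer that is rebuilt more often. The earlier algorithms remove a vertex once it is congested. A path with $h$ edges congests $h$ vertices, which costs a factor of $h$, while paths with more edges can be handled from scratch in time $\Ot(n^3/h)$. The two costs meet at $n^{2.5}$.

We instead put \emph{tolls} on the vertices and raise them multiplicatively with congestion, as in online routing \cite{AAFPW97}. A stored path only has to be as short as the best path of toll at most $1$. Routing a path then increases the sum of all tolls by an amount that does not depend on its number of edges. The shortest paths of larger toll are hit by a set of \emph{hubs} whose size is about the sum of the tolls, and these hubs go to the next layer.

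This requires a near-quadratic single-source algorithm that is exact in the weight and may exceed the toll budget by a constant factor. Ashvinkumar, Bernstein and Karczmarz \cite{ABK25} give such an algorithm for acyclic graphs, and one that approximates both quantities for general graphs; see also \cite{Ash26}. We prove the version that we need in Section~\ref{sec:sssp}. Its counting argument is in the spirit of the lazy Even--Shiloach trees of \cite{BC16,PVW20}.

Random hubs now give Theorem~\ref{thm:rand}. Deterministically, we can only choose hubs that hit paths we already know, and routing through these hubs raises tolls that may make the known paths useless. We break this cycle with the reweighting idea of Clarkson \cite{Cla95}: a pair whose path became expensive is routed again with twice the demand. This happens only $O(\log n)$ times to each pair. A binary search along the path we are looking for then shows that one of $O(\log^2 n)$ rounds succeeds.

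\section{Preliminaries}\label{sec:prelim}

We fix a vertex set $V$ of size $n$ and treat absent vertices as isolated. An update thus replaces the edges incident to one vertex. We assume that $n$ is larger than a suitable constant, and $\log$ has base $2$. Arithmetic has unit cost; edge weights are only added, subtracted and compared. For a non-negative function $f$, we write $\|f\|$ for the sum of its values. The indicator function of $D\subseteq V$ is $\one_D$.

A \emph{path} is always simple and may consist of one vertex. The weight of a walk $\pi$ is $w(\pi)$. By removing cycles, a walk can be \emph{shortcut} to a path with the same ends, no larger weight and no new vertices. The symbol $\bot$ may stand in place of a path; it has weight $\infty$ and no vertices.

We maintain a \emph{feasible potential} $\phi$, meaning that $w(u,v)+\phi(u)-\phi(v)\ge0$ for all edges. This takes $O(n^2)$ time per update. After an update at $v$, the old potential is feasible on $G\setminus\{v\}$, so Dijkstra's algorithm finds the distances from $v$. We choose $\phi(v)$ small enough for the edges entering $v$, and replace each other $\phi(u)$ by $\min\{\phi(u),\phi(v)+\dist(v,u)\}$. Hence Dijkstra's algorithm is available in every version of $G$.

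\paragraph{Tolls.} A \emph{toll function} is a map $x\colon V\to\mathbb{R}_{\ge0}$. The \emph{$x$-toll} of a path $P$ is $x(P)=\sum_{v\in P}x(v)$, and $P$ is \emph{$x$-light} if $x(P)\le1$. A \emph{route} from $s$ to $t$ is either $\bot$ or the concatenation of an $s$-$c$ path and a $c$-$t$ path, for some vertex $c$. These two paths are its \emph{pieces}, and its toll is the sum of their tolls.

Adapting a term from \cite{PW20}, we call a path or route from $s$ to $t$ \emph{$x$-improving} if its weight is at most that of every $x$-light $s$-$t$ path. It need not be light itself. It is \emph{$x$-improving through} $H\subseteq V$ if its weight is at most $w(P_1)+w(P_2)$ whenever $c\in H$, $P_1$ is an $x$-light $s$-$c$ path and $P_2$ is an $x$-light $c$-$t$ path. Both properties are preserved when tolls increase. They also survive updates in the following sense.

\begin{lemma}\label{lem:survive}
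Let $G'$ differ from $G$ only in edges incident to $D$, and let $x'\ge x+2\cdot\one_D$. A path or route that avoids $D$ and is $x$-improving (through $H$) in $G$ is $x'$-improving (through $H$) in $G'$.
\end{lemma}
\begin{proof}
An $x'$-light path of $G'$ avoids $D$, so it is an $x$-light path of $G$.
\end{proof}

\paragraph{Congestion.} Let $(\pi_e)$ be an indexed family of paths or routes with \emph{demands} $\mu(e)\ge0$. The \emph{load} of a vertex is the total demand of the members containing it, where the two pieces of a route are counted separately. The maximum load is the \emph{$\mu$-congestion}. For $\mu\equiv1$ we just say \emph{congestion}. If the $\mu$-congestion is at most $\gamma$, then every toll function $x$ satisfies
\begin{equation}\label{eq:markov}
\sum_e\mu(e)\,x(\pi_e)\le\gamma\|x\|.
\end{equation}
A family of paths of congestion $K$ has total size at most $nK$.

A \emph{table} $T$ on $S\subseteq V^2$ holds an $s$-$t$ route $T[s,t]$ for each $(s,t)\in S$. An entry consists of two pointers into a \emph{pool} of explicitly stored paths. Row $c$ and column $c$ of $T$ consist of the entries $T[c,\cdot]$ and $T[\cdot,c]$.

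For the deterministic data structure we need hitting sets whose rows and columns have low congestion. The next lemma is an application of the method of conditional expectations \cite{Rag88} and is proved in Appendix~\ref{app:hubs}. With an empty table it is the usual hitting set lemma.

\begin{lemma}\label{lem:hubs}
Let $\rho$ be a toll function and $\mathcal Q$ a family of paths of total size $q$. Let $T$ be a table whose pool has congestion at most $K$, and whose congestion for the demands $\rho(s)+\rho(t)$ is at most $K$. Assume $K\ge n$ and $q,K\le n^{O(1)}$. In deterministic time $\Ot(q+nK)$ we can find a set $H$ of $O((\|\rho\|+1)\log n)$ vertices such that
\begin{enumerate}
\item $H$ meets every path of $\mathcal Q$ of $\rho$-toll at least $1/16$, and
\item the rows of $T$ indexed by $H$ together have congestion $O(K\log n)$, and so do the columns.
\end{enumerate}
\end{lemma}

\section{The Framework}

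We first reduce the problem to processing a short sequence of batches of decreasing size. This is a standard rebuilding scheme; compare \cite{NSW17,JS21} and the layers of \cite{PW20,Mao24}. By adding isolated vertices we arrange that $n=b^L$ for integers $b\ge2$ and $L\ge1$. Put
\[
k_i=n/b^i\qquad(0\le i\le L).
\]
A \emph{staged algorithm} works as follows. Stage $0$ computes a state $\mathcal S_0$ from a graph $G_0$; we put $D_0=\emptyset$. For $1\le i\le L$, stage $i$ receives $\mathcal S_{i-1}$, a graph $G_i$, and a set $D_i$ of at most $2k_i$ vertices such that $G_i$ and $G_{i-1}$ differ only in edges incident to $D_i$. It computes a self-contained state $\mathcal S_i$, working on a copy of its input.

\begin{lemma}\label{lem:reduction}
Suppose that each stage $i$ takes time at most $k_it_0$ and space at most $s_0$, where $t_0,s_0\ge n^2$. Then we can provide, after each update, a state $\mathcal S_L$ for which $G_L$ is the current graph. The worst-case update time is $O(Lbt_0)$, the space is $O(Ls_0)$, and the preprocessing time is $O(nt_0)$.
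\end{lemma}
\begin{proof}
Initially we run all stages on the input graph. For $i<L$, we start a new run of stage $i$ every $k_{i+1}$ updates. It uses a snapshot of the current graph and, if $i>0$, the newest finished state of stage $i-1$. We spread the run over the next $k_{i+1}$ updates, at a cost of $O(bt_0)$ each. The newest finished state of stage $i$ is therefore always at most $2k_{i+1}$ updates out of date, as stage $i+1$ requires. Stage $L$ is run in full after every update. For each stage we only keep its newest finished state, its current run and the input of that run.
\end{proof}

The rest of this section develops three deterministic procedures that both data structures use.

\subsection{Improving Paths from a Single Source}\label{sec:sssp}

\begin{lemma}\label{lem:sssp}
Given a graph on $N\ge2$ vertices with a feasible potential, a source $s$ and a toll function $x$, we can compute in $O(N^2\log^2N)$ time, for every vertex $t$, an $x$-improving $s$-$t$ path (possibly $\bot$) of toll at most $4$.
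\end{lemma}

Using the potential, we may assume that the weights are non-negative. We split each vertex $v$ into \emph{nodes} $v^-$ and $v^+$, joined by an \emph{inner} edge $(v^-,v^+)$ of weight $0$ and \emph{cost} $\lceil Nx(v)\rceil$. An edge $(u,v)$ becomes an \emph{outer} edge $(u^+,v^-)$ of the same weight and cost $0$. A light path has cost less than $2N$.

Let $B$ be the least power of two larger than $4N$. Each node has a \emph{level} in $\{0,\dots,B-1\}$. It is initially $B-1$, and it decreases when we find a path of smaller cost. We explore paths in order of weight, as in Dijkstra's algorithm. Scanning all outgoing edges at each change of level would take cubic time, so we only scan selected edges.

Consider a dyadic interval $I\subseteq\{0,\dots,B-1\}$ with $|I|\ge2$, and let $\midp(I)$ be the largest element of its lower half. A node is a \emph{resident} of $I$ while its level lies in $I$. The \emph{window} of $I$ consists of
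\begin{itemize}
\item the $|I|$ current residents that entered first (all residents, if there are fewer), and
\item the $|I|$ nodes that left $I$ most recently (all that left, if there are fewer).
\end{itemize}
The initial residents are ordered arbitrarily. Whenever a node joins the window, including at initialization, we create a \emph{link} $(u,v,\midp(I))$ for each outer edge $(u,v)$ between that node and another member of the window, in either direction.

A priority queue holds \emph{offers} $(\kappa,u,r)$, consisting of a key, a node and a level. It starts with $(0,s^-,0)$. We repeatedly extract an offer $(\kappa,u,r)$ of minimum key. If $r$ is not below the level of $u$, we discard it. Otherwise we \emph{accept} it and do the following.
\begin{enumerate}
\item Set the level of $u$ to $r$, update the windows and create the new links.
\item If $u=v^-$, insert the offer $(\kappa,v^+,r+\lceil Nx(v)\rceil)$. Its \emph{predecessor} is the offer just accepted.
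\item \emph{Fire} each link $(u',v',r')$ that has not yet fired and for which $u'$ has level at most $r'$. To do so, take the first accepted offer at $u'$ of level at most $r'$, and let $\kappa'$ be its key. With it as predecessor, insert the offer $(\max\{\kappa,\kappa'+w(u',v')\},v',r')$.
\end{enumerate}
When the queue is empty, we return for each $t$ the chain of predecessors of the first accepted offer at $t^+$ of level below $4N$. If there is no such offer, we return $\bot$.

\begin{proof}[Proof of Lemma~\ref{lem:sssp}]
A node enters and leaves each interval at most once, so it joins each window at most twice. A window has at most $2|I|$ members. Thus $I$ gives rise to $O(N|I|)$ links, and there are $O(NB\log B)$ links in total. At most $2NB$ offers are accepted, and each affects $O(\log B)$ windows. For every node $u$ and level $r$ we store the waiting links $(u,\cdot,r)$ and the first accepted offer at $u$ of level at most $r$. With a binary heap the total time is $O(N^2\log^2N)$.

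The chain of an offer $(\kappa,u,r)$ is a walk from $s^-$ to $u$ of weight at most $\kappa$ and cost at most $r$. Levels never decrease along a chain, whereas successive accepted offers at one node have strictly decreasing levels. So the chain of an accepted offer is a path. The returned paths have cost below $4N$ and hence toll at most $4$.

It remains to show that they are improving. The extracted keys are non-decreasing. By \emph{time $\tau$} we mean the first moment between extractions at which the queue has no key that is at most $\tau$. Let $P$ be a light $s$-$t$ path with nodes $u_0=s^-,\dots,u_p=t^+$. Let $\tau_q$ be the weight of its prefix ending at $u_q$, and let $a_q$ be the level of $u_q$ at time $\tau_q$. Then $a_0=0$. It suffices to prove $a_p<4N$: since $4N\le B-1$, an offer of level below $4N$ and key at most $w(P)$ was then accepted at $t^+$.

If $(u_q,u_{q+1})$ is an inner edge, then $a_{q+1}-a_q$ is at most its cost, by step 2. Suppose that it is an outer edge and that $a_{q+1}>a_q$. Let $I_q$ be the smallest dyadic interval containing both values, so that $a_q\le\midp(I_q)<a_{q+1}$. Let $Z_q$ be the set of nodes that are residents of $I_q$ at some moment from time $\tau_q$ to time $\tau_{q+1}$. We claim that
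\begin{equation}\label{eq:crowd}
|Z_q|>|I_q|.
\end{equation}
Suppose not. Then at time $\tau_{q+1}$ all residents of $I_q$ are in the window, including $u_{q+1}$. The node $u_q$ is in the window too: if it has left $I_q$, then it and all nodes that left after it belong to $Z_q$. So the link $(u_q,u_{q+1},\midp(I_q))$ exists, and it has fired, because $u_q$ had level $a_q$ already at time $\tau_q$. The resulting offer has key at most $\tau_{q+1}$. This gives $a_{q+1}\le\midp(I_q)$, a contradiction.

For each integer $0\le r<a_p$, let $q(r)$ be the first index with $a_{q(r)+1}>r$. Then $a_{q(r)}\le r<a_{q(r)+1}$, and $q(r)$ is non-decreasing in $r$. Since $P$ costs less than $2N$, fewer than $2N$ values of $r$ belong to inner edges. Each other value $r$ lies in $I_{q(r)}$. The inclusion-maximal intervals among these $I_{q(r)}$ are disjoint. For each of them, choose one $r$ that gives rise to it.

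If $I_{q(r)}$ lies below $I_{q(r')}$ for two chosen values, then $r<r'$ and $q(r)<q(r')$, so $\tau_{q(r)+1}\le\tau_{q(r')}$. As levels only decrease, a node of $Z_{q(r)}$ is below $I_{q(r')}$ from time $\tau_{q(r)+1}$ on. The chosen sets $Z_{q(r)}$ are therefore disjoint. There are $2N$ nodes, so by \eqref{eq:crowd} the maximal intervals have total size at most $2N$. Hence $a_p<4N$.
\end{proof}

\subsection{Repairing Paths to and from Hubs}

Let $H\subseteq V$ be a set of hubs and $x$ a toll function. A \emph{labeling} for $(H,x)$ has, for each $c\in H$ and $v\in V$, an outgoing \emph{slot} for a $c$-$v$ path and an incoming slot for a $v$-$c$ path. Each slot is either \emph{missing} or holds an $x$-improving path (possibly $\bot$), called its \emph{label}. Given a labeling, we call a path \emph{tame} if its vertices are covered by at most one label together with one path of $x$-toll at most $4$.

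As in \cite{ACK17}, we recompute the paths of a hub only for the affected targets. The new tolls start afresh in each call. By \eqref{eq:markov} they make few old labels expensive, and we simply count those labels as affected too.

\begin{lemma}\label{lem:labels}
Suppose we are given a labeling for $(H,x)$ of congestion at most $K$, where $K\ge n$. Let $S$ be a set of slots containing all missing ones, with demands $\nu$ such that $\|\nu\|\le m$, where $m\ge1$. In time $\Ot(n|S|+mnK)$ we can compute a toll function $z$ with $\|z\|\le16m$ and a tame $(x+z)$-improving label for each slot of $S$, such that the new labels have $\nu$-congestion at most $2\log(10n)$. The space is $\Ot(nK)$ plus the size of the output.
\end{lemma}
\begin{proof}
We treat the outgoing slots. The incoming ones are treated in the reversed graph, and the two toll functions are added.

Start with $z\equiv1/n$. If the slots of a hub $c$ in $S$ have total demand above $1$, add $2$ to $z(c)$ and give these slots the label $\bot$. This is improving, as no light path starts at $c$. There are at most $m$ such hubs.

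Process the other hubs $c$ one at a time. Let $\lambda(t)$ be the input label from $c$ to $t$, and let $U$ be the set of $t$ for which $\lambda(t)$ is missing or has $z$-toll above $1$. For $t\notin U$ we reuse $\lambda(t)$. For the other targets, add a source $s^*$ of toll $0$ to $G[U]$. For each $t\in U\setminus\{c\}$, add an edge $(s^*,t)$ of weight
\[
\min_{u\notin U}\ w(\lambda(u))+w(u,t),
\]
if this is finite. If $c\in U$, add an edge $(s^*,c)$ of weight $0$. The potential extends to $s^*$, which has no incoming edges. Apply Lemma~\ref{lem:sssp} with tolls $x+z$. In each returned path, replace the first edge by the walk it represents, and shortcut the result. The path obtained is tame and has $z$-toll at most $5$.

To see that it is improving, let $P$ be an $(x+z)$-light path from $c$ to $t\in U$. If $P$ lies in $U$, it is available in the auxiliary graph. Otherwise let $u$ be its last vertex outside $U$. The prefix of $P$ up to $u$ is $x$-light, so it has weight at least $w(\lambda(u))$. In both cases the auxiliary graph has a light $s^*$-$t$ path of weight at most $w(P)$.

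We keep only the paths for slots in $S$. Let $\ell_c(v)\le1$ be the load that they put on $v$. Before moving to the next hub, we multiply each $z(v)$ by $1+\ell_c(v)$. This increases $\|z\|$ by at most $5$ times the demand of $c$. In the end, $\|z\|\le1+2m+5m\le8m$.

A toll is only raised in this way when it is at most $5$, so $\prod_c(1+\ell_c(v))\le10n$ for every $v$. Since $1+\ell\ge2^\ell$ on $[0,1]$, the total load of $v$ is at most $\log(10n)$.

Finding all sets $U$ takes $O(nK)$ time. By \eqref{eq:markov}, applied to the final $z$, their sizes sum to at most $|S|+8mK$. The auxiliary computation for one hub takes $\Ot(n|U|)$ time, and all loads and toll updates together take $O(n|S|+n^2)$ time.
\end{proof}

\subsection{Routing Pairs through Hubs}

We next combine labels into routes. Taking the best hub for each pair is not enough, since a label may then be used far more often than its demand anticipated. We correct the demands over a logarithmic number of rounds.

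\begin{lemma}\label{lem:pairs}
Suppose we are given a labeling for $(H,x)$ with congestion at most $K$ and at most $mK$ missing slots, where $n\le K\le n^3$ and $m\ge1$. Let $S\subseteq V^2$ have demands $\mu$ with $\|\mu\|\le m$. In time $\Ot(mnK+|S||H|)$ and space $\Ot(nK)$ we can compute a toll function $z$ with $\|z\|=O(m\log^3n)$ and a table on $S$ such that
\begin{enumerate}
\item every entry is $(x+z)$-improving through $H$ and has tame pieces, and
\item the table has $\mu$-congestion $O(\log^2n)$, and its pool has congestion $O(K\log^2n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each pair $(s,t)$ of demand above $1$ gets the entry $\bot$, and we add $2$ to $z(s)$. We split the other pairs greedily into $O(m)$ groups, each of total demand at most $1$. Let $\gamma=1+2\log(10n)$ and $\sigma=\lfloor1+\log(\gamma K)\rfloor$. Give each slot the demand $\nu_1=1/K$. We run rounds $a=1,\dots,2\sigma+1$, each with three steps.

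First, let $S_a$ consist of the slots that are missing in the input or have $\nu_a>1/K$. Apply Lemma~\ref{lem:labels} to the \emph{input} labeling and $S_a$, with demands $\nu_a$, and add the resulting tolls to $z$. Together with the input labels outside $S_a$, we get a labeling $\lambda_a$ for $(H,x+z)$ without missing slots. Its labels are tame and have $\nu_a$-congestion at most $\gamma$. In particular, its congestion is at most $\gamma K$.

Second, start an auxiliary toll function $p\equiv1/n$ and process the groups in turn. Each pair $(s,t)$ in the group takes a route $\lambda_a(s,c)\circ\lambda_a(c,t)$ of minimum weight among the hubs $c$ for which both labels have $p$-toll at most $1$. If there is no such route, it takes $\bot$. Then multiply each $p(v)$ by $1+\ell(v)/2$, where $\ell(v)\le2$ is the load that the group puts on $v$. This increases $\|p\|$ by at most the demand of the group, so $\|p\|\le2m$ throughout. A value $p(v)$ is only raised when it is at most $1$. As in the previous proof, the routes of this round therefore have $\mu$-congestion at most $2\log(2n)$.

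Third, call a slot \emph{spoiled} if its label has $p$-toll above $1$ at the end of the round. Obtain $\nu_{a+1}$ from $\nu_a$ by doubling the demands of the spoiled slots.

In the end each pair takes its best route over all rounds. The pool consists of all the $\lambda_a$, which gives the second property and tameness.

A slot that is spoiled in round $a$ has a label other than $\bot$, so its demand $\nu_a$ is at most $\gamma$. Each slot is thus spoiled at most $\sigma$ times. Given a pair $(s,t)$ and a hub $c$, there is hence a round in which neither of their two slots is spoiled. Since $p$ only increases, $c$ was eligible for $(s,t)$ in that round. Both labels are $(x+z)$-improving, which gives the first property.

By \eqref{eq:markov}, $\|\nu_{a+1}\|-\|\nu_a\|\le2\gamma m$. The total demand of $S_a$ is therefore at most
\[
m+2(\|\nu_a\|-\|\nu_1\|)=O(m\log^2n),
\]
and $|S_a|=O(mK\log^2n)$. So the calls to Lemma~\ref{lem:labels} take $\Ot(mnK)$ time and contribute $O(m\log^3n)$ to $\|z\|$. In each round a pair takes $O(|H|)$ time. A group takes another $\Ot(nK)$ time: we evaluate $p$ on all labels, sum the demand sent along each label, and scan the labels once to find the loads.
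\end{proof}

The congestion bounds in Lemmas~\ref{lem:labels} and~\ref{lem:pairs} do not depend on $m$. Larger demands only cost more time and more tolls.

\section{Efficient Data Structures}

We now give two staged algorithms. In both, stage $i$ creates a layer $i$ and repairs the layers $j<i$, and it adds tolls of total $\Ot(k_i)$. The two subsections are independent, and the second is the simpler one.

\subsection{An Almost Optimal Deterministic Algorithm}\label{sec:det}

Let $L$ be a constant and $b=\lceil n^{1/L}\rceil$. Padding to $n=b^L$ increases $n$ by at most a constant factor. In this subsection $\Ot(\cdot)$ hides powers of $\log n$ whose exponents depend only on $L$. Define the constants
\[
R_{-1}=0,\qquad R_i=4R_{i-1}+20,\qquad\Lambda=2R_L.
\]
With a toll function $\rho$ we associate the demands $\hat\rho(s,t)=(\rho(s)+\rho(t))/(bn)$ on $V^2$. Note that $\|\hat\rho\|=2\|\rho\|/b$.

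Layer $j$ consists of a table $T_j$ on $V^2$ and three toll functions $X_j$, $Y_j$ and $\rho_j$. The layer is responsible for the $X_j$-light paths. Its own routes have small $Y_j$-toll, which lets layer $j+1$ use them. The function $\rho_j$ is a fractional set of hubs for repairing the layer. We put $X_{-1}=0$ and $\delta_j=\max\{X_{j-1}-\rho_j,0\}$.

\begin{invariant}\label{inv:det}
After stage $i$, the following hold for every $j\le i$.
\begin{enumerate}
\item Every entry of $T_j$ is an $X_j$-improving route in $G_i$ of $Y_j$-toll at most $R_i$.
\item $T_j$ has $\hat\rho_j$-congestion $\Ot(1)$, and its pool has congestion $\Ot(bn)$.
\item $Y_j\le X_j$ and $\rho_j\ge bk_j/n$ pointwise. If $j\ge1$, then $Y_{j-1}\ge\Lambda X_j$.
\item $\|X_j\|=\Ot(k_j)$, $\|\rho_j\|=\Ot(bk_j)$ and $\|\delta_j\|=\Ot(k_i)$.
\end{enumerate}
\end{invariant}

Stage $i$ begins by adding a layer $i$ with $X_i=Y_i=0$ and $\rho_i=X_{i-1}+bk_i/n$, in which all entries are missing. The main work is done by a recursive procedure $\Reroute$. It reads the layers as they are at this point and does not modify them.

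\begin{lemma}\label{lem:reroute}
Consider stage $i$, and assume that the invariant held after stage $i-1$ if $i>0$. Let $j\le i$ and $m\ge k_i$. Let $y\ge2\cdot\one_{D_i}$ be a toll function and let $\mu$ be demands on $V^2$, with $\|y\|,\|\mu\|\le m$. Then $\Reroute(j,y,\mu)$ returns a table $T$ on $V^2$ and a toll function $z\ge y$ such that
\begin{enumerate}
\item every entry is a $(2X_j+z)$-improving route in $G_i$,
\item every entry has $(Y_j+y)$-toll at most $R_i/2$,
\item $T$ has $(\hat\rho_j+\mu)$-congestion at most $\gamma_j=\Ot(1)$, and its pool has congestion $\Ot(bn)$, and
\item $\|z\|=\Ot(m)$.
\end{enumerate}
It takes time $\Ot(mbn^2)$ and space $\Ot(bn^2)$. Neither $\gamma_j$ nor the hidden factors depend on $m$, $y$ or $\mu$.
\end{lemma}

We first describe the procedure. Put $x=X_j+y$. An entry of $T_j$ is \emph{usable} if it is not missing and has $y$-toll at most $1$. A usable entry avoids $D_i$, so it is $x$-improving in $G_i$ by Lemma~\ref{lem:survive}. Let $S$ be the set of pairs whose entry is not usable or which have $\mu(s,t)>\hat\rho_j(s,t)$. Pairs outside $S$ keep their entries. Let $\mu'$ equal $\hat\rho_j+\mu$ on $S$ and $0$ elsewhere.

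Suppose first that $j\ge1$. Put
\[
\sigma=\lfloor1+\log(\gamma_{j-1}n^2)\rfloor,\qquad A=2\sigma(\lceil\log n\rceil+1)+1,\qquad\nu_1=\hat\rho_{j-1}.
\]
For $a=1,\dots,A$ we run the following round.
\begin{enumerate}
\item Call $\Reroute(j-1,\ \Lambda y,\ \mu'+\nu_a-\hat\rho_{j-1})$. Let $F_a$ and $\eta_a$ be the table and the toll function that it returns.
\item Let $\mathcal Q$ consist of the pool of $F_a$ and all one-vertex paths. Apply Lemma~\ref{lem:hubs} to $\mathcal Q$ twice. With $\rho_j$ and the table $T_j$ (which is empty if $j=i$), it gives a set $H'_a$. With $2\delta_j+\eta_1+\dots+\eta_a$ and an empty table, it gives a set $H''_a$. Let $H_a=H'_a\cup H''_a$.
\item Form a labeling for $(H_a,x)$. The slots of hubs in $H'_a$ receive the corresponding usable entries of $T_j$, shortcut to paths. All other slots are missing. Apply Lemma~\ref{lem:pairs} to this labeling, $S$ and $\mu'$. Let $E_a$ and $\zeta_a$ be the resulting table and toll function.
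\item Call a pair \emph{spoiled} if its entry in $F_a$ has $\zeta_a$-toll above $1/4$. Obtain $\nu_{a+1}$ from $\nu_a$ by doubling the demands of the spoiled pairs.
\end{enumerate}
Each pair in $S$ takes the entry of minimum weight among $F_1,E_1,\dots,E_A$. We return the resulting table and
\[
z=2(y+\zeta_1+\dots+\zeta_A).
\]
For $j=0$ we put $A=1$, $H'_1=V$ and $H''_1=\emptyset$, run only step 3, and omit $F_1$.

\begin{proof}[Proof of Lemma~\ref{lem:reroute}]
We use induction on $j$.

\emph{Tolls of the entries.} A usable entry has $(Y_j+y)$-toll at most $R_{i-1}+1$. As $Y_j+y\le x$, a tame path has $(Y_j+y)$-toll at most $R_{i-1}+5$. So an entry of $E_a$ has $(Y_j+y)$-toll at most $2R_{i-1}+10=R_i/2$. By induction, an entry of $F_a$ has $(Y_{j-1}+\Lambda y)$-toll at most $R_i/2$. Since $Y_{j-1}+\Lambda y\ge\Lambda x$, we get
\begin{equation}\label{eq:cheap}
x(F_a[s,t])\le1/4\qquad\text{for all }s,t.
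\end{equation}
This proves property 2.

\emph{Congestion.} Outside $S$ we have $\hat\rho_j+\mu\le2\hat\rho_j$, so the retained entries contribute $\Ot(1)$. By induction $F_a$ has $(\mu'+\nu_a)$-congestion at most $\gamma_{j-1}$. Each $E_a$ has $\mu'$-congestion $O(\log^2n)$. Adding these bounds gives $\gamma_j$.

By Lemma~\ref{lem:hubs} and the invariant, $|H'_a|=\Ot(bk_j)$, and the rows and columns of $T_j$ indexed by $H'_a$ together have congestion at most $K$, for a fixed $K=\Ot(bn)$ with $K\ge bn$. The same holds for $j=0$, because $k_0=n$ and $\hat\rho_0\ge2/n$. We use this $K$ in step 3. The pool of $T$ is the union of the pools of $T_j,F_1,E_1,\dots,E_A$, so it has congestion $\Ot(bn)$. This proves property 3.

\emph{Total toll.} First, $\|\mu'\|=\Ot(m)$. Indeed, the pairs with $\mu>\hat\rho_j$ have total $\hat\rho_j$-demand at most $m$. The unusable pairs have total $\hat\rho_j$-demand $\Ot(m)$, by \eqref{eq:markov} if $j<i$, and because $\|\hat\rho_i\|=\Ot(k_i)$ if $j=i$.

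Similarly, the hubs in $H'_a$ have at most $K\|y\|$ missing slots if $j<i$, and $\Ot(nbk_i)$ if $j=i$. The other hubs have at most $2n|H''_a|$ slots. So Lemma~\ref{lem:pairs} applies with size parameter $\Ot(m+|H''_a|/b)$, and
\begin{equation}\label{eq:zeta}
\|\zeta_a\|=\Ot(m+|H''_a|/b).
\end{equation}
For $j=0$ this proves property 4. For $j\ge1$, let $M=\sum_{a\le A}\|\zeta_a\|$. By \eqref{eq:markov}, the pairs spoiled in round $a$ have total $\nu_a$-demand at most $4\gamma_{j-1}\|\zeta_a\|$. Hence $\|\nu_a-\hat\rho_{j-1}\|\le4\gamma_{j-1}M$. Every recursive call therefore has size parameter $\Ot(m+M)$, and $\|\eta_a\|=\Ot(m+M)$. Also $\|\delta_j\|=\Ot(bk_i)$, by the invariant for stage $i-1$ or because $\delta_i=0$. Thus $|H''_a|=\Ot(bm+M)$. Summing \eqref{eq:zeta} over the rounds gives
\[
M\le g\cdot(m+M/b)
\]
for a polylogarithmic $g$ that does not depend on $m$ or $M$. Since $b=n^{1/L}\ge2g$ for large $n$, we conclude that $M\le2gm$. This proves property 4.

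\emph{Time and space.} We now know that the $O(\log^2n)$ recursive calls and the calls to Lemma~\ref{lem:pairs} have size parameter $\Ot(m)$, and that $|H''_a|=\Ot(bm)$. From $\hat\rho_j\ge k_j/n^2$ we get $|S|=\Ot(mn^2/k_j)$. Hence
\[
|S||H_a|\le|S||H'_a|+n^2|H''_a|=\Ot(mbn^2).
\]
Steps 2 and 4, and forming the labeling, take $\Ot(bn^2)$ time. The total time is thus $\Ot(mbn^2)$. Each level of the recursion stores polylogarithmically many tables, each of size $\Ot(bn^2)$.

\emph{The entries are improving.} This is clear outside $S$, as $x\le2X_j+z$. Let $(s,t)\in S$ and let $P$ be a $(2X_j+z)$-light $s$-$t$ path in $G_i$. Then
\begin{equation}\label{eq:half}
(x+\zeta_a)(P)\le1/2\qquad\text{for every }a.
\end{equation}
If $P$ meets some $H_a$, then $w(E_a[s,t])\le w(P)$ and we are done. This covers $j=0$. Let $j\ge1$, and suppose for a contradiction that $w(T[s,t])>w(P)$.

Put $\xi_a=2X_{j-1}+\eta_1+\dots+\eta_a$. The entries of $F_1,\dots,F_a$ are all $\xi_a$-improving. We have $\xi_a\le2\rho_j+(2\delta_j+\eta_1+\dots+\eta_a)$. By step 2, $H_a$ therefore meets every piece in $F_a$ of $\xi_a$-toll above $1/4$, and it contains every vertex of $\xi_a$-toll above $1/4$.

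Call a subpath $Q$ of $P$ \emph{exposed} in round $a$ if, in at least one of $F_1,\dots,F_a$, the entry for the ends of $Q$ has weight larger than $w(Q)$. In that case every path with the same ends and weight at most $w(Q)$ has $\xi_a$-toll above $1$. An exposed subpath stays exposed in later rounds. By our assumption, $P$ is exposed in round $1$.

We follow one exposed subpath $Q$ through the rounds, starting with $Q=P$. For each subpath with at least two edges, fix a middle vertex that splits it into two \emph{halves}. In each round, as long as $Q$ has an exposed half, we replace $Q$ by that half. Over all rounds, $Q$ takes at most $\lceil\log n\rceil+1$ values.

Consider $Q$ in round $a$ after these replacements. If it had at most one edge, one of its vertices would have $\xi_a$-toll above $1/2$, and $P$ would meet $H_a$. So $Q$ has two halves, and neither is exposed. Their entries in $F_a$ form a walk of weight at most $w(Q)$. As $Q$ is exposed, the four pieces of these entries have total $\xi_a$-toll above $1$. One of the two entries, say $\pi$, therefore contains a hub $c\in H_a$.

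Suppose that the pair of $\pi$ is not spoiled in round $a$. In $P$, replace the corresponding half of $Q$ by $\pi$. This gives an $s$-$t$ walk through $c$ of weight at most $w(P)$. By \eqref{eq:half}, \eqref{eq:cheap} and step 4, its vertices have total $(x+\zeta_a)$-toll at most $1/2+1/4+1/4=1$. Splitting the walk at $c$ and shortcutting both parts gives two $(x+\zeta_a)$-light paths. So $w(E_a[s,t])\le w(P)$, contrary to our assumption.

Hence in each of the $A$ rounds, the pair of ends of a half of the current $Q$ is spoiled. At most $2(\lceil\log n\rceil+1)$ pairs occur in this role. A pair that is spoiled in round $a$ has an entry other than $\bot$ in $F_a$, so its demand $\nu_a$ is at most $\gamma_{j-1}$. Since $\nu_1\ge1/n^2$, each pair is spoiled at most $\sigma$ times. This accounts for at most $A-1$ rounds, a contradiction. Property 1 follows.
\end{proof}

We can now complete stage $i$. Put $z_{i+1}=0$. For $j=i,i-1,\dots,0$, compute
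\[
y_j=\Lambda(\one_{D_i}+z_{j+1}),\qquad(T'_j,z_j)=\Reroute(j,y_j,\hat\delta_j).
\]
After all these calls, replace each layer $j$ by the table $T'_j$ and the functions
\[
X'_j=2X_j+z_j,\qquad Y'_j=2Y_j+y_j,\qquad\rho'_j=2(\rho_j+\delta_j).
\]

\begin{lemma}\label{lem:detstage}
Stage $i$ establishes Invariant~\ref{inv:det}. It takes time $\Ot(k_ibn^2)$ and space $\Ot(bn^2)$.
\end{lemma}
\begin{proof}
We have $\|\hat\delta_j\|=2\|\delta_j\|/b=\Ot(k_i)$ and $|D_i|\le2k_i$. There are at most $L+1$ calls. By downward induction on $j$, each has size parameter $\Ot(k_i)$ and returns $\|z_j\|=\Ot(k_i)$. This gives the time and space bounds.

Part 1 of the invariant follows from properties 1 and 2 of Lemma~\ref{lem:reroute}, as $Y'_j\le2(Y_j+y_j)$. Part 2 follows from property 3, as $\hat\rho'_j=2(\hat\rho_j+\hat\delta_j)$. Part 3 follows from $y_j\le z_j$, $\rho'_j\ge\rho_j$ and $y_{j-1}\ge\Lambda z_j$.

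For part 4, the bounds on $\|X'_j\|$ and $\|\rho'_j\|$ hold because $k_i\le k_j$. We always have $\delta_0=0$. For $j\ge1$ we have $\rho'_j\ge2X_{j-1}$, so the new $\delta_j$ is at most $z_{j-1}$. The hidden exponents grow from stage to stage, but there are only $L+1$ stages.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
It remains to read off the distances from $\mathcal S_L$. Here $\|X_L\|=\Ot(1)$. By Lemma~\ref{lem:hubs} we find a set $H$ of $\Ot(1)$ vertices that meets all pool paths of $T_L$ and all one-vertex paths of $X_L$-toll at least $1/16$. We run Dijkstra's algorithm to and from each vertex of $H$, and output
\[
\min\Big\{w(T_L[s,t]),\ \min_{c\in H}\dist(s,c)+\dist(c,t)\Big\}.
\]
This takes $\Ot(bn^2)$ time, and the value is never below $\dist(s,t)$.

Let $P$ be a shortest $s$-$t$ path and suppose that $w(T_L[s,t])>w(P)$. Let $v$ be the first vertex on $P$ with $w(T_L[s,v])>\dist(s,v)$. Then no shortest $s$-$v$ path is $X_L$-light. If $v=s$, this gives $s\in H$. Otherwise let $u$ precede $v$ on $P$. The route $T_L[s,u]$ followed by the edge $(u,v)$ is a shortest $s$-$v$ walk, so $v$ or one of the two pieces has toll above $1/3$. In both cases $H$ meets a shortest $s$-$t$ walk, and the output is correct.

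By Lemmas~\ref{lem:reduction} and~\ref{lem:detstage}, the worst-case update time is $\Ot(b^2n^2)=\Ot(n^{2+2/L})$ and the space is $\Ot(n^{2+1/L})$. We choose $L>2/\epsilon$.
\end{proof}

\subsection{A Near-Optimal and Space-Efficient Las-Vegas Algorithm}\label{sec:rand}

Random hubs also hit paths that are not yet known \cite{UY91}. A layer can therefore keep the same hubs throughout its life, and no recursion is needed. We take $b=2$ and $L=\log n$, after padding $n$ to a power of two. In this subsection $\Ot(\cdot)$ hides a fixed power of $\log n$.

Let $C$ be a large integer constant. When an edge is inserted, we give it a second weight drawn uniformly from $\{1,\dots,n^C\}$, and we compare weights lexicographically. This creates no negative cycle, and the first coordinate of a distance is the original distance. For a toll function $z$, let $\Sample(z)$ consist of $\lceil C\|z\|\log^2n\rceil$ independent vertices, each drawn with probability proportional to $z$.

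Layer $j$ consists of a hub set $H_j$, a toll function $X_j$, a labeling $\lambda_j$ for $(H_j,X_j)$ without missing slots, and a table $T_j$ on $V^2$ that is $X_j$-improving through $H_j$. The state $\mathcal S_i$ contains the layers $0,\dots,i$ and a toll function $z_i$. Let $h=C'\log^9n$ for a sufficiently large constant $C'$. Stage $i$ is as follows.
\begin{enumerate}
\item Create layer $i$ with $X_i=0$ and with all slots and entries missing. Its hubs are $H_0=V$ if $i=0$, and $H_i=D_i\cup\Sample(z_{i-1})$ otherwise.
\item In each layer $j<i$, add $2\cdot\one_{D_i}$ to $X_j$, and mark the labels and entries that meet $D_i$ as missing.
\item In each layer $j\le i$, fill the missing slots by Lemma~\ref{lem:labels}, with demand $1/(hn)$ each. Let $z'_j$ be the resulting tolls. Then fill the missing entries by Lemma~\ref{lem:pairs}, with demand $k_j/n^2$ each, using the repaired labeling for $(H_j,X_j+z'_j)$. Let $z''_j$ be the resulting tolls.
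\item Put $z_i=\sum_{j\le i}(z'_j+z''_j)$, and add $z_i$ to every $X_j$.
\end{enumerate}
By Lemma~\ref{lem:survive}, all layers then have the required properties in $G_i$.

\begin{lemma}\label{lem:randstage}
For every outcome of the random choices, $|H_i|\le hk_i$ and $\|z_i\|=O(k_i\log^7n)$. Stage $i$ takes time $\Ot(k_in^2)$ and space $\Ot(n^2)$.
\end{lemma}
\begin{proof}
We use induction on $i$. No constant in the $O(\cdot)$ bounds below depends on $C'$.

Each stage adds $O(hn\log n)$ to the congestion of $\lambda_j$, so this congestion is always at most some $K=O(hn\log^2n)$. Likewise, $T_j$ always has congestion $O(\log^3n)$ for the demands $k_j/n^2$, and its pool has congestion $O(K\log^3n)$.

Recall that $|D_i|\le2k_i$. For $j<i$, the missing slots therefore have total demand $O(k_i\log^2n)$, and the missing entries have total demand $O(k_i\log^3n)$. For $j=i$, these totals are $2|H_i|/h\le2k_i$ and $k_i$. Hence $\|z'_j+z''_j\|=O(k_i\log^6n)$ and $\|z_i\|=O(k_i\log^7n)$. For $i<L$ it follows that $|H_{i+1}|=O(k_{i+1}\log^9n)$, which is at most $hk_{i+1}$ if $C'$ is large enough.

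Layer $j$ has $\Ot(k_in)$ missing slots, $\Ot(k_in^2/k_j)$ missing entries and $\Ot(k_j)$ hubs. So both calls in step 3 take $\Ot(k_in^2)$ time. All labelings and pools have congestion $\Ot(n)$, which gives the space bound.
\end{proof}

To read off the distances from $\mathcal S_L$, we draw $H_{L+1}=\Sample(z_L)$, which has $\Ot(1)$ vertices. We run Dijkstra's algorithm to and from each of them and compute
\[
d(s,t)=\min\Big\{\min_{j\le L}w(T_j[s,t]),\ \min_{c\in H_{L+1}}\dist(s,c)+\dist(c,t)\Big\}.
\]
Clearly $d\ge\dist$. Write $H_{>j}=H_{j+1}\cup\dots\cup H_{L+1}$. For every $j\le L$ we \emph{test} two conditions:
\begin{itemize}
\item every vertex of $X_j$-toll above $1/2$ lies in $H_{>j}$;
\item every label of $\lambda_j$, say from $u$ to $v$, that has weight at most $d(u,v)$ and $X_j$-toll above $1/2$ meets $H_{>j}$.
\end{itemize}
All of this takes $\Ot(n^2)$ time. If the test succeeds, we output $d$. Otherwise we compute the output by the Floyd--Warshall algorithm.

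\begin{lemma}\label{lem:test}
If the test succeeds, then $d=\dist$.
\end{lemma}
\begin{proof}
Let $t$ be reachable from $s$. Let $j\le L+1$ be the largest index such that some shortest $s$-$t$ walk contains a vertex $c\in H_j$. It exists because $H_0=V$. If $j=L+1$ we are done, so assume $j\le L$.

No shortest $s$-$t$ walk meets $H_{>j}$. By the test, every vertex on such a walk has $X_j$-toll at most $1/2$. So does every label of $\lambda_j$ that is a subpath of such a walk.

Take a shortest $c$-$t$ path $P$. We show, along $P$, that the label $\lambda_j(c,v)$ is a shortest path for each $v\in P$. For $v=c$ this holds because the one-vertex path is light. Suppose it holds for $u$, and let $v$ be the next vertex. Then $\lambda_j(c,u)$ is a subpath of a shortest $s$-$t$ walk, so its toll is at most $1/2$. Appending $v$ and shortcutting gives a light shortest $c$-$v$ path. As $\lambda_j(c,v)$ is improving, it is a shortest path too.

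In particular $\lambda_j(c,t)$ is a shortest path, and its toll is at most $1/2$. By symmetry the same holds for $\lambda_j(s,c)$. Since $T_j$ is $X_j$-improving through $H_j$, we get $w(T_j[s,t])\le\dist(s,t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
By Lemma~\ref{lem:test} the output is always correct. It therefore reveals nothing about the random choices, and we may regard the sequence of updates as fixed. By Lemmas~\ref{lem:reduction} and~\ref{lem:randstage}, it suffices to show that the test succeeds with high probability after any given update.

The isolation lemma \cite{MVV87} states that, if $q$ elements receive independent uniform weights from $\{1,\dots,W\}$, then any fixed non-empty family of subsets has a unique member of minimum weight with probability at least $1-q/W$. So all shortest paths of the current graph are unique with probability at least $1-n^{4-C}$. Condition on a choice of all second weights for which this holds.

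Let $P$ be one of the at most $n^2$ shortest paths, one-vertex paths included, and let $l\le L$. Given $z_l$, if $z_l(P)>1/(2L+2)$, then $\Sample(z_l)$ misses $P$ with probability at most
\[
\exp\big(-CL^2/(2L+2)\big)\le n^{-C/4}.
\]
For large $C$, with high probability no such miss occurs. Now observe that
\[
X_j=\sum_{l=j}^Lz_l+2\sum_{l=j+1}^L\one_{D_l}
\qquad\text{and}\qquad D_l\subseteq H_l.
\]
Hence, for every $j\le L$, every shortest path of $X_j$-toll above $1/2$ meets $H_{>j}$.

For a shortest $s$-$t$ path $P$, take the largest $j$ such that $P$ meets $H_j$. Either $j=L+1$, or $P$ is $X_j$-light and $w(T_j[s,t])\le w(P)$. Thus $d=\dist$. Every label considered by the test is then a shortest path, and so the test succeeds.
\end{proof}

\section{Conclusion}

The worst-case update time of fully-dynamic APSP has exponent $2$, with or without randomization. Our deterministic bound still falls short of $\Ot(n^2)$. Each level of the recursion in $\Reroute$ loses a polylogarithmic factor, so we cannot afford the logarithmically many layers of the Las-Vegas algorithm. Whether a deterministic data structure with polylogarithmic overhead exists remains open. We also have not tried to optimize the logarithmic factors in Theorem~\ref{thm:rand}, which are much larger than those of the amortized algorithms.

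\appendix
\section{Proof of Lemma~\ref{lem:hubs}}\label{app:hubs}

We cannot afford to compute the load of every row on every vertex. We therefore control the first and second pieces separately, by two families of vectors $a\in[0,1]^V$.
\begin{itemize}
\item For each vertex $v$, let $a^v_c$ be $1/n$ times the number of entries in row $c$ whose first piece contains $v$.
\item For each pool path $\pi$, let $a^\pi_c$ be the number of entries in row $c$ whose second piece is $\pi$. This is $0$ or $1$, because the last vertex of $\pi$ determines the column.
\end{itemize}
Each family has at most $n^2$ non-zero coordinates in total. A pool path can be a first piece only in the row of its first vertex. So we obtain all these vectors in $O(nK)$ time, by scanning the table and then each pool path once. We add the symmetric vectors for the columns, and the all-ones vector.

Suppose that each vertex $c$ is put in $H$ independently with probability $p_c=\min\{1,C\rho(c)\ln n\}$, for a large constant $C$. A path of $\rho$-toll at least $1/16$ is missed with probability at most $n^{-C/16}$. For each of our vectors $a$, let $Z_a=\sum_{c\in H}a_c$ and $\bar Z_a=\sum_cp_ca_c$. Since $e^u\le1+2u$ on $[0,1]$, we have $\mathbb E[e^{Z_a}]\le e^{2\bar Z_a}$. Define
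\[
\Phi=\big|\{Q\in\mathcal Q:\rho(Q)\ge1/16,\ Q\cap H=\emptyset\}\big|+\sum_a\exp(Z_a-2\bar Z_a-C\ln n).
\]
There are polynomially many paths and vectors, so $\mathbb E[\Phi]<1/2$ for large $C$.

We decide the vertices one at a time, never increasing the conditional expectation of $\Phi$. Each path and each vector contributes a product with one factor per vertex in its support, and a decision changes only the factors of that vertex. The total time is therefore $\Ot(q+nK)$. It suffices to evaluate the terms with inverse-polynomial relative error.

The resulting set has $\Phi<1$. So it meets all the required paths, and every vector satisfies
\[
Z_a\le C\ln n\cdot\Big(1+2\sum_c\rho(c)a_c\Big).
\]
The all-ones vector gives the bound on $|H|$. The rows indexed by $H$ put a load of
\[
nZ_{a^v}+\sum_{\pi\ni v}Z_{a^\pi}\le C\ln n\cdot(n+K+2K)=O(K\log n)
\]
on a vertex $v$. Here we used that at most $K$ pool paths contain $v$, and that the load of $T$ on $v$ for the demands $\rho(s)$ is at most $K$. The columns are symmetric. \qed

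\end{document}
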